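\documentclass[11pt]{amsart}

\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sech}{sech}

\newcommand{\R}{\mathbf R}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title[Isoperimetric inequality for minimal surfaces of large area]{The hyperbolic isoperimetric inequality for\\ minimal surfaces of large area}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that a compact minimal surface in a Cartan--Hadamard manifold of curvature at most $-1$ satisfies the sharp isoperimetric inequality $L^2\geq4\pi A+A^2$ of the hyperbolic plane, once its area exceeds an absolute constant. There is no restriction on the codimension, the topology, or the number of boundary curves, and the inequality extends to all immersed surfaces if the total mean curvature is added to $L$. The main step is a stronger estimate for surfaces whose boundary curves are short, obtained by integrating a monotonicity formula and a mod $2$ degree inequality over pairs of points. Surfaces with a long boundary curve are treated by cone comparison and a connectedness argument.
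\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Cartan--Hadamard manifold, that is, a complete simply connected Riemannian manifold of nonpositive sectional curvature, and suppose that this curvature is at most $-1$. The isoperimetric problem for minimal surfaces \cite{choe-gulliver1992,choe1999,choe2005} asks whether the area $A$ and the boundary length $L$ of every compact minimal surface in $M$ satisfy $L^2\geq4\pi A+A^2$, as they do for domains in the hyperbolic plane $\Hyp^2$. We show that the answer is yes whenever $A$ exceeds an absolute constant. Below, $\Sigma$ is a smooth compact surface immersed in $M$, with boundary $\Gamma$ and mean curvature vector $H$ (the trace of the second fundamental form). It may be disconnected or nonorientable, and $\Gamma$ may be empty.

\begin{theorem}\label{thm:main}
There is an absolute constant $A_0$ such that if $M$ has curvature at most $-1$, and $\Sigma\subset M$ has area $A\geq A_0$, then
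\begin{equation}\label{eq:main}
\Big(L+\int_\Sigma|H|\Big)^2\geq4\pi A+A^2 .
\end{equation}
Equality holds if and only if $\Sigma$ is embedded, totally geodesic, and isometric to a round disk in $\Hyp^2$.
\end{theorem}

For minimal surfaces, \eqref{eq:main} was known for disks by Bol's inequality \cite{bol1941}, and for surfaces whose boundary is radially connected from a point of the surface by the work of Choe--Gulliver \cite{choe-gulliver1992} in hyperbolic space and Choe \cite{choe1999} in variable curvature. The latter results cover one or two boundary curves. For arbitrary boundaries one has the linear inequality $L\geq A$ \cite{yau1975,choe-gulliver1992b} and the nonsharp inequality of Hoffman--Spruck \cite{hoffman-spruck1974}. The Euclidean problem, which goes back to Carleman \cite{carleman1921}, was settled in codimension at most two by Brendle \cite{brendle2021}, at most four by Han--Xu \cite{han-xu2026}, and for surfaces in every codimension by Li--Wu--Zhou \cite{li-wu-zhou2026}; these proofs use the linear structure of $\R^n$. Recent sharp inequalities in Cartan--Hadamard manifolds \cite{chen-ghomi-wang2026,openai-generalized,openai-fillings,adnr2026} concern domains or least-volume fillings, and do not apply to minimal surfaces which fail to minimize area. See \cite{choe2005,burago-zalgaller1988} for further history.

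Inequality \eqref{eq:main} is a lower bound for the excess of $L+\int|H|$ over $A$, and this bound is always less than $2\pi$. Most of the work goes into showing that a large surface with only short boundary curves has nearly twice that excess:

\begin{theorem}\label{thm:short}
For all $\ell,\eps>0$ there is a constant $A_1=A_1(\ell,\eps)$ with the following property. If $M$ has curvature at most $-1$, every component of $\Gamma$ has length at most $\ell$, and $A\geq A_1$, then
\begin{equation}\label{eq:short}
L+\int_\Sigma|H|\geq A+4\pi-\eps .
\end{equation}
\end{theorem}

The proof of Theorem~\ref{thm:short} uses integrals over $\Sigma\times\Sigma$, in the tradition of Banchoff--Pohl \cite{banchoff-pohl1971}. The device of pairing a Green-type identity with a degree formula for radial projection is due to Chen--Ghomi--Wang \cite{chen-ghomi-wang2026}, who applied it to hypersurfaces of constant mean curvature. Li--Wu--Zhou \cite{li-wu-zhou2026} gained a factor of $2$ in $\R^n$ from a parity count for linear projections. Here we use a mod $2$ degree for radial projection followed by projection to the tangent plane, which makes sense in any $M$. The new point is that negative curvature allows this estimate to be localized, by an exponential weight, without any loss.

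We begin with the consequences of the first variation formula (Section~\ref{sec:first}), and then establish the weighted estimate (Section~\ref{sec:chords}). A surface which is large and nearly extremal contains a long, almost geodesic curve, and most points of this curve see very little boundary nearby. Centering the weight at such a point yields \eqref{eq:short} (Section~\ref{sec:short}). If instead some boundary curve is long, we apply the cone comparison of Choe--Gulliver to that curve alone, and show that the remaining boundary costs more than it can contribute (Section~\ref{sec:long}). The two cases together give \eqref{eq:main}.

The constant $A_0$ does not depend on the dimension of $M$ or on a lower curvature bound, but our proof makes it very large. We do not settle the problem for area less than $A_0$, nor its counterpart for curvature at most $0$ (Note~\ref{note:range}).

\section{First Variation Estimates}\label{sec:first}

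From now on $M$ has curvature at most $-1$. We identify points of $\Sigma$ with their images in $M$, but all lengths and areas are computed on $\Sigma$, so they count multiplicity. We write $|\cdot|$ for area, $B_\rho(p)$ for the closed ball in $M$ of radius $\rho$ about $p$, and $r_p\coloneqq\dist(p,\cdot)$. Integrals over $\Sigma$ with no indicated measure are with respect to area.

\subsection{The deficit}
Let $\nu$ be the outward unit conormal of $\Gamma$, and define a measure on $\Sigma$ by $d\mu\coloneqq ds_\Gamma+|H|\,dA$. Set
$$
\cL\coloneqq\mu(\Sigma)=L+\int_\Sigma|H|,\qquad D\coloneqq\cL-A .
$$
We call $D$ the \emph{deficit} of $\Sigma$. A round disk in $\Hyp^2$ with perimeter $t$ has area $t-\delta(t)$, where
$$
\delta(t)\coloneqq2\pi+t-\sqrt{t^2+4\pi^2}<2\pi .
$$
So \eqref{eq:main} is equivalent to $D\geq\delta(\cL)$, and \eqref{eq:short} says that $D\geq4\pi-\eps$.

Let $\eta\coloneqq\nu$ on $\Gamma$, and $\eta\coloneqq-H/|H|$ at interior points where $H\neq0$. For a smooth vector field $X$ on $M$, let $\Div_\Sigma X$ be the trace of $\nabla X$ on $T\Sigma$. The first variation formula reads
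\begin{equation}\label{eq:first-variation}
\int_\Sigma\Div_\Sigma X=\int\langle X,\eta\rangle\,d\mu .
\end{equation}
For $x\in\Sigma$ with $r_p(x)>0$, let $\beta_p(x)\in[0,1]$ be the length of the component of $\nabla r_p(x)$ normal to $\Sigma$. Write $r=r_p$ and $\beta=\beta_p$. By Hessian comparison, $\nabla^2r\geq\coth r\,(g-dr\otimes dr)$, where $g$ is the metric of $M$. Hence, for $\varphi\geq0$,
\begin{equation}\label{eq:radial}
\Div_\Sigma\big(\varphi(r)\nabla r\big)\geq\varphi'(r)(1-\beta^2)+\varphi(r)\coth r\,(1+\beta^2).
\end{equation}

\subsection{Two potentials}
We split the kernel $1/\sinh r$ as $h(r)+k(r)$, where
$$
h(r)\coloneqq1-\tanh\frac r2=\frac{1-e^{-r}}{\sinh r},\qquad
k(r)\coloneqq\coth r-1=\frac{e^{-r}}{\sinh r}.
$$
Since $h(r)=2/(e^r+1)$, we have
\begin{equation}\label{eq:h}
e^{-r}\leq h(r)\leq2e^{-r},\qquad|(\log h)'|\leq1 .
\end{equation}
For $p\in M$ set
$$
U(p)\coloneqq\int h(r_p)\,d\mu,\qquad Q(p)\coloneqq\int k(r_p)\,d\mu .
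$$

\begin{lemma}\label{lem:deficit}
For every $p\in M$,
\begin{equation}\label{eq:cone-bound}
A+\int_\Sigma\beta_p^2\tanh^2\frac{r_p}2\leq\int\tanh\frac{r_p}2\,\langle\nabla r_p,\eta\rangle\,d\mu .
\end{equation}
Furthermore,
\begin{equation}\label{eq:UD}
U(p)\leq D,\qquad\int_\Sigma k(r_p)\leq D .
\end{equation}
\end{lemma}

\begin{proof}
For $\varphi(r)=\tanh(r/2)$ the field $\varphi\nabla r$ is smooth, and the right side of \eqref{eq:radial} equals $1+\beta^2\tanh^2(r/2)$. So \eqref{eq:first-variation} gives \eqref{eq:cone-bound}, and thus $A\leq\cL-U(p)$. For $\varphi(r)=r/\sqrt{r^2+\eps^2}$ we obtain $\int_\Sigma\varphi(r)\coth r\leq\cL$. Letting $\eps\to0$ yields $\int_\Sigma\coth r\leq\cL$, which is the last inequality.
\end{proof}

\subsection{Monotonicity}
The next lemma is a form of the monotonicity formula in negative curvature \cite{anderson1982}. For an interior point $x$ of $\Sigma$, let $m(x)\geq1$ be the number of interior points of $\Sigma$ with the same image as $x$.

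\begin{lemma}\label{lem:monotonicity}
For all $p\in M$ and $\rho>0$,
\begin{equation}\label{eq:growth}
|\Sigma\cap B_\rho(p)|\leq\tfrac12e^\rho\,U(p).
\end{equation}
For every interior point $x$ of $\Sigma$,
\begin{equation}\label{eq:green}
2\pi m(x)+2\int_\Sigma\frac{\cosh r_x}{\sinh^2r_x}\,\beta_x^2\leq U(x)+Q(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth nonincreasing function which equals $1$ on $[0,\rho]$ and $0$ on $[\rho+\eps,\infty)$, and take $\varphi(r)\coloneqq\int_0^r\chi(t)\sinh t\,dt/\sinh r$. The right side of \eqref{eq:radial} is then
$$
\chi+(2\varphi\coth r-\chi)\beta^2 .
$$
The coefficient of $\beta^2$ is nonnegative, because $\varphi\geq\chi\tanh(r/2)$ and $2\tanh(r/2)\coth r\geq1$. Apply \eqref{eq:first-variation} and let $\eps\to0$. With $r=r_p$ and $\bar r\coloneqq\min\{r,\rho\}$, we find
\begin{equation}\label{eq:mono}
|\Sigma\cap B_\rho(p)|+2(\cosh\rho-1)\int_{\Sigma\setminus B_\rho(p)}\frac{\cosh r}{\sinh^2r}\,\beta_p^2
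\leq\int\frac{\cosh\bar r-1}{\sinh r}\,d\mu .
\end{equation}
The integrand on the right is at most
$$
h(r)\,\frac{\cosh\bar r-1}{1-e^{-\bar r}}=h(r)\,\frac{e^{\bar r}-1}2,
$$
which gives \eqref{eq:growth}. For \eqref{eq:green}, set $p=x$, divide \eqref{eq:mono} by $\cosh\rho-1$, and let $\rho\to0$.
\end{proof}

Integrating \eqref{eq:green} over $\Sigma$, and using both parts of \eqref{eq:UD}, we get $2\pi A\leq DA+D\cL$, or
\begin{equation}\label{eq:simon}
\cL^2\geq2\pi A+A^2 .
\end{equation}
This is Simon's argument, see \cite[\S4]{topping2008}, and it misses \eqref{eq:main} by a factor of $2$ in the linear term. Everything so far remains valid when $\Gamma$ is only piecewise smooth.

\subsection{Tubes about geodesics}
The deficit also bounds the amount of boundary near a geodesic, along its entire length.

\begin{lemma}\label{lem:tube}
Let $\gamma\subset M$ be a complete geodesic, and $d\coloneqq\dist(\gamma,\cdot)$. Then for all $R>0$,
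$$
\mu\big(\{d\leq R\}\big)\leq e^{2R}D .
$$
\end{lemma}

\begin{proof}
We recall the comparison for $\nabla^2d$; cf.\ \cite{heintze-karcher1978}. At a point off $\gamma$, a unit vector $\xi\perp\nabla d$ is the final value $J(d)$ of a Jacobi field $J$ along the perpendicular from $\gamma$, with $J(0)$ tangent and $J'(0)$ normal to $\gamma$. By the curvature bound,
$$
\nabla^2d(\xi,\xi)=\langle J'(d),J(d)\rangle\geq\int_0^d\big(|J'|^2+|J|^2\big)\,dt .
$$
Minimizing over the possible functions $|J|$ shows that this is at least $\tanh d$, and at least $\coth d$ if $J(0)=0$. The condition $J(0)=0$ holds on a subspace of codimension one in $(\nabla d)^\perp$.

Now consider the smooth field $X\coloneqq\nabla\log\cosh d=\tanh d\,\nabla d$. The symmetric operator $\nabla X$ has eigenvalue $\sech^2d$ in the direction $\nabla d$. Its eigenvalues on $(\nabla d)^\perp$ are at least $\tanh^2d$, and all but one of them are at least $1$. So the sum of any two eigenvalues is at least $1$, and $\Div_\Sigma X\geq1$. By \eqref{eq:first-variation}, $D\geq\int(1-\tanh d)\,d\mu\geq\int e^{-2d}\,d\mu$.
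\end{proof}

\subsection{Thickness}
The following is a local version of Topping's diameter estimate \cite{topping2008}, and we adapt his covering argument.

\begin{lemma}\label{lem:thick}
Let $x\in\Sigma$, and $\Sigma_x$ be the component of $\Sigma$ containing $x$. If $r_x\geq1$ somewhere on $\Sigma_x$, then
\begin{equation}\label{eq:thick}
\max\big\{|\Sigma\cap B_2(x)|,\ \mu(B_2(x))\big\}\geq\tfrac1{20}.
\end{equation}
In any case,
\begin{equation}\label{eq:U-lower}
U(x)\geq\tfrac1{150}\min\{1,\mu(\Sigma_x)\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\Sigma$, and $a(\rho)\coloneqq|\Sigma\cap B_\rho(z)|$. We claim that if $\mu(B_\rho(z))\leq\rho/2$ for all $0<\rho\leq1$, then $a(1)\geq1/4$. The hypothesis forces $z\notin\Gamma$, so $a(\rho)>\rho^2/4$ for small $\rho$. For almost every $\rho\leq 1$ we may apply \eqref{eq:simon} to $\Sigma\cap B_\rho(z)$, and the coarea formula gives
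$$
\sqrt{2\pi a(\rho)}\leq a'(\rho)+\rho/2 .
$$
Let $\rho_1\leq1$ be maximal such that $a(\rho)\geq\rho^2/4$ on $(0,\rho_1)$. Then $a'\geq3\rho/4$ almost everywhere on that interval. Since $a$ is nondecreasing, $a(\rho_1)\geq3\rho_1^2/8$, and therefore $\rho_1=1$. This proves the claim.

Suppose that $r_x\geq1$ somewhere on $\Sigma_x$, and $|\Sigma\cap B_2(x)|<1/4$. For each $s\in(0,1)$ choose $z_s\in\Sigma_x$ with $r_x(z_s)=s$. By the claim, there is $\rho_s\in(0,1]$ with $\mu(B_{\rho_s}(z_s))>\rho_s/2$. Vitali's lemma yields disjoint intervals $[s_j-\rho_{s_j},s_j+\rho_{s_j}]$ whose fivefold enlargements cover $(0,1)$. The corresponding balls are disjoint and lie in $B_2(x)$. So $1\leq10\sum_j\rho_{s_j}\leq20\,\mu(B_2(x))$, which proves \eqref{eq:thick}.

By \eqref{eq:h} and \eqref{eq:growth}, both quantities in \eqref{eq:thick} are at most $e^2U(x)$, and $20e^2<150$. If $r_x<1$ on $\Sigma_x$, then $U(x)\geq\mu(\Sigma_x)/e$. So \eqref{eq:U-lower} holds in either case.
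\end{proof}

\section{Integrals over Chords}\label{sec:chords}

In deriving \eqref{eq:simon} we discarded the integral on the left side of \eqref{eq:green}. Here we show that, on average, this integral is as large as the term $2\pi$ next to it, up to an error controlled by $Q$. Throughout this section every component $\Gamma_i$ of $\Gamma$ has length at most $\ell$, and $r=\dist(x,y)$ for $x,y\in\Sigma$.

\subsection{The degree inequality}

\begin{lemma}\label{lem:degree}
Let $x$ be an interior point of $\Sigma$ with $m(x)=1$, whose image does not lie on that of $\Gamma$. Then
$$
\int_\Sigma\frac{\beta_x(y)\beta_y(x)}{\sinh^2r}\,dA(y)\geq\pi-12(1+\ell)\,Q(x).
$$
\end{lemma}

\begin{proof}
For $y\in\Sigma\setminus\{x\}$ let $\theta(y)\coloneqq\exp_x^{-1}(y)/r$, and let $\Phi(y)$ be the orthogonal projection of $\theta(y)$ to $T_x\Sigma$. Thus $\Phi$ takes values in the closed unit disk of $T_x\Sigma$. Its differential at $y$ is a composition of three maps. The first is the orthogonal projection $T_y\Sigma\to(\nabla r_x)^\perp$, with singular values $1$ and $\beta_x(y)$. The second is the differential $(\nabla r_x)^\perp\to\theta^\perp$ of radial projection, whose norm is at most $1/\sinh r$ by Rauch's theorem. The third is the orthogonal projection $\theta^\perp\to T_x\Sigma$, whose adjoint has singular values $1$ and $\beta_y(x)$. Hence
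$$
|\textup{Jac}\,\Phi(y)|\leq\frac{\beta_x(y)\beta_y(x)}{\sinh^2r}.
$$
By the area formula, it remains to show that the part of the open unit disk omitted by $\Phi$ has area at most $12(1+\ell)Q(x)$.

Let $v$ be an omitted point, and remove from $\Sigma$ a small geodesic disk centered at $x$. As the disk shrinks, the restriction of $\Phi$ to its boundary converges to a parametrization of the unit circle, so it winds once around $v$. The map $(\Phi-v)/|\Phi-v|$ sends the remaining compact surface to a circle, and so the sum of its degrees on the boundary components is even. This does not require an orientation. Consequently one of the curves $\Phi(\Gamma_i)$ has nonzero winding number about $v$.

The length of $\Phi(\Gamma_i)$ is at most $a_i+b_i$, where $a_i$ and $b_i$ are the integrals of $1/\sinh r$ over $\Gamma_i\cap\{r<1\}$ and $\Gamma_i\cap\{r\geq1\}$ respectively. The points about which this curve winds lie in the unit disk, and also in a disk of radius $(a_i+b_i)/2$. So they occupy an area of at most
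$$
\min\{\pi,(a_i+b_i)^2\}\leq4a_i+4b_i^2,
$$
as one sees by treating the cases $a_i\geq b_i$ and $a_i<b_i$ separately. Now $1/\sinh r\leq3k(r)$ for $r<1$, and $1/\sinh^2r\leq3k(r)$ for $r\geq1$. Thus $a_i\leq3\int_{\Gamma_i}k(r)\,ds$, and $b_i^2\leq3\ell\int_{\Gamma_i}k(r)\,ds$ by the Cauchy--Schwarz inequality. Summing over $i$ completes the proof.
\end{proof}

\subsection{The weighted inequality}
The integrand of Lemma~\ref{lem:degree} is symmetric in $x$ and $y$, while that of \eqref{eq:green} is not, so the two can be compared only after a second integration. The factor $\cosh r$ in \eqref{eq:green} is exactly what allows that integration to carry an exponential weight.

\begin{proposition}\label{prop:weighted}
Let $o\in M$, and $w\coloneqq e^{-2r_o}$. Then
\begin{equation}\label{eq:weighted}
(4\pi-D)\int_\Sigma w\leq25(1+\ell)\int_\Sigma wQ .
\end{equation}
\end{proposition}

\begin{proof}
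By the triangle inequality,
$$
w(x)+w(y)=2\sqrt{w(x)w(y)}\,\cosh\big(r_o(x)-r_o(y)\big)\leq2\sqrt{w(x)w(y)}\,\cosh r .
$$
Therefore
$$
\big(w(x)\beta_x(y)^2+w(y)\beta_y(x)^2\big)\cosh r\geq\big(w(x)+w(y)\big)\beta_x(y)\beta_y(x).
$$
Divide by $\sinh^2r$ and integrate over $\Sigma\times\Sigma$, where $\{r=0\}$ is a null set. By symmetry,
$$
\int_{\Sigma\times\Sigma}w(x)\,\frac{\cosh r}{\sinh^2r}\,\beta_x(y)^2\geq\int_{\Sigma\times\Sigma}w(x)\,\frac{\beta_x(y)\beta_y(x)}{\sinh^2r}.
$$
Multiplying \eqref{eq:green} by $w(x)$, integrating, and using $U\leq D$, we obtain
$$
\int_\Sigma w\,(D+Q)\geq\int_\Sigma w(x)\Big(2\pi m(x)+2\int_\Sigma\frac{\beta_x(y)\beta_y(x)}{\sinh^2r}\,dA(y)\Big)dA(x).
$$
For almost every $x$, the expression in parentheses is at least $4\pi-24(1+\ell)Q(x)$. This is clear if $m(x)\geq2$, and follows from Lemma~\ref{lem:degree} if $m(x)=1$. Hence \eqref{eq:weighted} holds.
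\end{proof}

\subsection{The error term}
The potential $U$ controls the integral of $e^{-r_o}$ with respect to $\mu$. The right side of \eqref{eq:weighted} involves a kernel which decays strictly faster.

\begin{lemma}\label{lem:error}
For every $o\in M$ and $R>0$,
$$
\int_\Sigma e^{-2r_o}Q\leq14D\,\Big(\mu(B_R(o))+e^{-R/3}D\Big).
$$
\end{lemma}

\begin{proof}
Fix $y\in\Sigma$, and let $d\coloneqq\dist(o,y)$. On $\{r_y\leq1\}$ we have $e^{-2r_o}\leq e^2e^{-4d/3}$. On $\{r_y>1\}$ we have $k(r_y)\leq3e^{-2r_y}$, and since $r_o+r_y\geq d$,
$$
e^{-2r_o}k(r_y)\leq3e^{-4d/3}e^{-2(r_o+r_y)/3}\leq\tfrac32\,e^{-4d/3}\big(e^{-4r_o/3}+e^{-4r_y/3}\big).
$$
By \eqref{eq:growth} and \eqref{eq:UD}, for every $p\in M$,
$$
\int_\Sigma e^{-4r_p/3}=\frac43\int_0^\infty e^{-4\rho/3}\,|\Sigma\cap B_\rho(p)|\,d\rho\leq2D .
$$
Together with $\int_\Sigma k(r_y)\leq D$, these estimates give
$$
\int_\Sigma e^{-2r_o}k(r_y)\leq(e^2+6)D\,e^{-4d/3}\leq14D\,e^{-4r_o(y)/3}.
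$$
Now integrate in $y$ with respect to $\mu$. By \eqref{eq:h}, the integral of $e^{-4r_o/3}$ over $\{r_o>R\}$ is at most $e^{-R/3}U(o)\leq e^{-R/3}D$.
\end{proof}

\section{Proof of the Inequality for Short Boundary Curves}\label{sec:short}

To deduce Theorem~\ref{thm:short} from Proposition~\ref{prop:weighted}, we need a point $o$ with a definite amount of area nearby, and almost none of $\mu$ within a large distance. We find it on a long curve in $\Sigma$ which stays close to a geodesic.

\subsection{An almost geodesic curve}

\begin{lemma}\label{lem:curve}
Let $T>0$, and suppose that $A>e^{T+1}D$. Then there is a curve $\alpha\colon[0,T]\to\Sigma$ such that, for all $s,t\in[0,T]$,
\begin{equation}\label{eq:quasi}
|t-s|-1\leq\dist\big(\alpha(s),\alpha(t)\big)\leq|t-s| .
\end{equation}
\end{lemma}

\begin{proof}
Fix a point $p\in M$ not on $\Sigma$. Let $r=r_p$, $\beta=\beta_p$, and let $X$ be the component of $\nabla r$ tangent to $\Sigma$. Its intrinsic divergence is $\Div X=\Div_\Sigma\nabla r+\langle H,\nabla r\rangle$. Set
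$$
G\coloneqq\Div X-1+|H| .
$$
By \eqref{eq:radial} with $\varphi=1$, and the divergence theorem,
\begin{equation}\label{eq:G}
G\geq\beta^2,\qquad\Div X\leq1+G,\qquad\int_\Sigma G+\int_\Gamma\big(1-\langle X,\nu\rangle\big)\,ds=D .
\end{equation}
Extend $X$ to a compactly supported field on a slightly larger surface, and let $\phi_t$ be the flow of $-X$. For an interior point $x$ of $\Sigma$, let $\tau(x)\in(0,\infty]$ be the first time $t$ when either $\int_0^tG(\phi_s(x))\,ds=1$ or $\phi_t(x)\in\Gamma$. Let $S_1$, $S_2$ be the sets of points with $\tau\leq T$ which are stopped for the first and the second reason respectively.

If $t\leq\tau(x)$, then by \eqref{eq:G} the Jacobian of $\phi_t$ at $x$ satisfies
\begin{equation}\label{eq:flow-jacobian}
\textup{Jac}\,\phi_t(x)=\exp\Big(-\int_0^t\Div X(\phi_s(x))\,ds\Big)\geq e^{-t-1}.
\end{equation}
Since $\phi_t$ is injective,
$$
|S_1|\leq\int_0^T\!\!\int_{\{\tau>t\}}G\circ\phi_t\,dA\,dt\leq\int_0^Te^{t+1}dt\int_\Sigma G\leq e^{T+1}\int_\Sigma G .
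$$
Each $x\in S_2$ has the form $\phi_{-t}(y)$ with $t=\tau(x)\leq T$, $y\in\Gamma$, and $\langle X,\nu\rangle\leq0$ at $y$. At such a pair $(y,t)$, by \eqref{eq:flow-jacobian}, the map $(y,t)\mapsto\phi_{-t}(y)$ has Jacobian at most $e^{t+1}|\langle X,\nu\rangle|\leq e^{t+1}(1-\langle X,\nu\rangle)$. So the area formula gives
$$
|S_2|\leq e^{T+1}\int_\Gamma\big(1-\langle X,\nu\rangle\big)\,ds .
$$
By \eqref{eq:G}, $|S_1|+|S_2|\leq e^{T+1}D<A$. Hence $\tau(x)>T$ for some $x$. The curve $\alpha(t)\coloneqq\phi_t(x)$, $0\leq t\leq T$, lies in $\Sigma$ and has speed at most $1$. Furthermore $(r\circ\alpha)'=-1+\beta^2$, and $\int_0^T\beta^2\,dt\leq\int_0^TG\,dt\leq1$ along $\alpha$. This yields \eqref{eq:quasi}.
\end{proof}

\subsection{A deep point}

\begin{lemma}\label{lem:deep}
For all $R\geq2$ and $0<\sigma<1/20$ there is a constant $A_2(R,\sigma)$ such that, if $D\leq4\pi$ and $A\geq A_2$, then some point $o\in\Sigma$ satisfies
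$$
\mu(B_R(o))\leq\sigma,\qquad|\Sigma\cap B_2(o)|\geq\tfrac1{20}.
$$
\end{lemma}

\begin{proof}
Set $T\coloneqq4\pi(2R+1)e^{2R+4}/\sigma$ and $A_2\coloneqq13e^{T+1}$. Let $\alpha$ be given by Lemma~\ref{lem:curve}, with end points $p$, $q$, and let $\gamma$ be the complete geodesic through them.

First we check that $\alpha$ stays within distance $2$ of $\gamma$. Let $z$ be a point of $\alpha$, let $z'$ be the nearest point to $z$ on the segment $pq$, and $b\coloneqq\dist(z,z')$. The angle between $z'z$ and $z'p$ is at least $\pi/2$, whenever it is defined. So by triangle comparison, $\cosh\dist(p,z)\geq\cosh b\,\cosh\dist(p,z')$, which gives $\dist(p,z)\geq b+\dist(p,z')-\log4$. The same holds with $q$ in place of $p$. By \eqref{eq:quasi},
$$
\dist(p,q)+1\geq T\geq\dist(p,z)+\dist(z,q)\geq\dist(p,q)+2b-2\log4,
$$
and thus $b<2$.

It follows that the balls $B_R(\alpha(t))$ lie within distance $R+2$ of $\gamma$. By \eqref{eq:quasi}, for each $y\in M$ the set of $t$ with $y\in B_R(\alpha(t))$ has diameter at most $2R+1$. Hence, by Fubini's theorem and Lemma~\ref{lem:tube},
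$$
\int_0^T\mu\big(B_R(\alpha(t))\big)\,dt\leq(2R+1)e^{2R+4}D\leq\sigma T .
$$
So $\mu(B_R(o))\leq\sigma$ for some $o=\alpha(t)$. Since $T\geq4$, one of $p$, $q$ is at distance at least $1$ from $o$, and \eqref{eq:thick} gives the area bound.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
We may assume that $D<4\pi$. Let $R\geq2$, $0<\sigma<1/20$, and $A\geq A_2(R,\sigma)$, and take $o$ from Lemma~\ref{lem:deep}. Then $\int_\Sigma e^{-2r_o}\geq e^{-4}/20$. So Proposition~\ref{prop:weighted} and Lemma~\ref{lem:error} yield
$$
4\pi-D\leq C(1+\ell)\big(\sigma+e^{-R/3}\big)
$$
for an absolute constant $C$. Choose $R$ and $\sigma$, depending only on $\ell$ and $\eps$, so that the right side is at most $\eps$, and set $A_1\coloneqq A_2(R,\sigma)$.
\end{proof}

\section{Proof of the Isoperimetric Inequality}\label{sec:long}

It remains to treat surfaces with a long boundary curve. Fix a component $\Gamma_0$ of $\Gamma$, with length $L_0$. Write $\mu=\mu_0+\mu_1$, where $\mu_0$ is arclength on $\Gamma_0$. Let $U=U_0+U_1$ be the corresponding splitting of the potential, and $L_1\coloneqq\mu_1(\Sigma)=\cL-L_0$. We will prove:

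\begin{proposition}\label{prop:long}
Suppose that $L_0\geq1$. Then, with $c\coloneqq3\cdot10^{-8}$,
$$
D\geq\delta(L_0)+c\,\min\Big\{1,\frac{L_1}{L_0}\Big\}.
$$
\end{proposition}

\subsection{Cone comparison}
We use Bol's inequality in the following form \cite{bol1941}, \cite[\S2.2]{burago-zalgaller1988}: a disk of curvature at most $-1$, whose boundary is rectifiable and has length $t$, has area at most $t-\delta(t)$. In the smooth case equality holds only for a round disk in $\Hyp^2$. The inequality persists if the disk has an interior cone point of angle at least $2\pi$, since such a point can be smoothed within the curvature bound at an arbitrarily small change in area.

Call $o\in M$ a \emph{center} of $\Gamma_0$ if either $o$ lies on $\Gamma_0$, or the directions at $o$ of the geodesics to the points of $\Gamma_0$ do not lie in an open hemisphere. The next lemma is the cone argument of \cite{choe-gulliver1992,choe1999}, applied to a single boundary curve.

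\begin{lemma}\label{lem:cone}
If $o$ is a center of $\Gamma_0$, then $D\geq\delta(L_0)+U_1(o)$.
\end{lemma}

\begin{proof}
Let $r(s)$ be the restriction of $r_o$ to $\Gamma_0$, as a function of arclength, and $u\coloneqq\sqrt{1-r'^2}$. Since $\nu$ is orthogonal to $\Gamma_0$, we have $\langle\nabla r_o,\nu\rangle\leq u$ there. So by \eqref{eq:cone-bound},
\begin{equation}\label{eq:split}
A\leq\int_0^{L_0}u\tanh\frac r2\,ds+L_1-U_1(o).
\end{equation}
Thus it suffices to show that
\begin{equation}\label{eq:bol}
\int_0^{L_0}u\tanh\frac r2\,ds\leq L_0-\delta(L_0).
\end{equation}

We first prove \eqref{eq:bol} for any positive $1$-Lipschitz function $r$ of period $L_0$ with $\int_0^{L_0}u/\sinh r\,ds\geq2\pi$. For $\eps>0$ let $\psi(s)\coloneqq\int_0^s(u+\eps)/\sinh r$. Consider the cone with metric $dr^2+\sinh^2r\,d\psi^2$ and total angle $\psi(L_0)>2\pi$. In this cone $(r(s),\psi(s))$ is a simple closed curve of length at most $(1+\eps)L_0$, and it encloses the area
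$$
\int_0^{L_0}(\cosh r-1)\,\psi'\,ds=\int_0^{L_0}(u+\eps)\tanh\frac r2\,ds .
$$
Applying Bol's inequality and letting $\eps\to0$ gives \eqref{eq:bol}.

Now let $o$ be a center which is not on $\Gamma_0$. The radial projection of $\Gamma_0$ to the unit sphere of $T_oM$ has length at most $\int u/\sinh r\,ds$, by Rauch's theorem. It has length at least $2\pi$, since a shorter closed curve lies in an open hemisphere \cite{horn1971}. So the previous paragraph applies. If $o$ lies on $\Gamma_0$, we may assume that $r(0)=r(L_0)=0$. Replace $r$ by $\max\{r,\eps\}$, and extend it by the constant $\eps$ over an additional interval of length $2\pi\sinh\eps$. The previous paragraph applies to this function, and \eqref{eq:bol} follows as $\eps\to0$.
\end{proof}

\subsection{Barycenters}
Any point where $U_0$ is not small lies near a center of $\Gamma_0$:

\begin{lemma}\label{lem:center}
For every $x\in M$ there is a center $o$ of $\Gamma_0$ such that
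$$
e^{\dist(o,x)}\,U_0(x)\leq48\,U_0(o).
$$
\end{lemma}

\begin{proof}
Let $\lambda$ be the measure $h(r_x)\mu_0$, whose total mass is $U_0(x)$, and let $o$ minimize the proper function $p\mapsto\int r_p\,d\lambda$. Let $\theta(y)$ be the unit vector at $o$ pointing toward $y$. Only finitely many points of $\Gamma_0$ have image $o$, so we may differentiate under the integral to obtain $\int\theta\,d\lambda=0$. In particular $o$ is a center.

We may assume that $d\coloneqq\dist(o,x)>0$. Since $\langle\theta,\theta(x)\rangle\geq-1$ and has mean zero with respect to $\lambda$, the set $S\subset\Gamma_0$ where $\langle\theta,\theta(x)\rangle\leq1/2$ has $\lambda(S)\geq U_0(x)/3$. On $S$, triangle comparison gives
$$
e^{r_x}\geq\cosh r_x\geq\cosh d\cosh r_o-\tfrac12\sinh d\sinh r_o\geq\tfrac18e^{d+r_o}.
$$
So by \eqref{eq:h}, $h(r_o)\geq e^dh(r_x)/16$ on $S$. Hence $U_0(o)\geq e^d\lambda(S)/16\geq e^dU_0(x)/48$.
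\end{proof}

\subsection{The long curve estimate}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
First assume that $\Sigma$ is connected, and set $E\coloneqq D-\delta(L_0)$. By Lemma~\ref{lem:cone},
\begin{equation}\label{eq:U1}
U_1(o)\leq E\qquad\text{for every center $o$ of $\Gamma_0$.}
\end{equation}
We may assume that $E<c$, and so $U_0\leq U\leq D<7$. Let $x\in\Sigma$, and take $o$ from Lemma~\ref{lem:center}. By \eqref{eq:h}, $U_1(x)\leq e^{\dist(o,x)}U_1(o)$. Therefore
$$
U_0(x)\,U_1(x)\leq48\,U_0(o)\,U_1(o)\leq336\,c<\frac1{300^2}.
$$
On the other hand, $U_0(x)+U_1(x)\geq1/150$ by \eqref{eq:U-lower}, since $\cL\geq1$. So $U_0\neq U_1$ everywhere on $\Sigma$. On $\Gamma_0$ we have $U_1\leq E<1/300$ by \eqref{eq:U1}, and hence $U_0>U_1$ there. As both potentials are continuous and $\Sigma$ is connected, $U_0>U_1$ on all of $\Sigma$. In particular $U_0\geq1/300$ on $\Sigma$. Now \eqref{eq:U1} and Fubini's theorem give
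$$
EL_0\geq\int U_1\,d\mu_0=\int U_0\,d\mu_1\geq\frac{L_1}{300},
$$
which proves the proposition in the connected case.

In general, apply this to the component of $\Sigma$ containing $\Gamma_0$. By \eqref{eq:UD} and \eqref{eq:U-lower}, any other component $\Sigma'$ has deficit at least $\min\{1,\mu(\Sigma')\}/150\geq c\min\{1,\mu(\Sigma')/L_0\}$. The deficit is additive over components, and $t\mapsto\min\{1,t\}$ is subadditive, so the proof is complete.
\end{proof}

\subsection{The main inequality}
We can now prove \eqref{eq:main}. Let $\ell\coloneqq10^9$, and let $A_0\coloneqq A_1(\ell,\pi)$ be given by Theorem~\ref{thm:short}. If every component of $\Gamma$ has length at most $\ell$, then $D\geq3\pi>\delta(\cL)$, and \eqref{eq:main} holds strictly.

Otherwise choose $\Gamma_0$ with $L_0>\ell$. Since $\delta'(t)=1-t/\sqrt{t^2+4\pi^2}\leq2\pi^2/t^2$,
$$
\delta(\cL)-\delta(L_0)\leq\frac{2\pi^2L_1}{L_0(L_0+L_1)}\leq\frac{2\pi^2}{L_0}\min\Big\{1,\frac{L_1}{L_0}\Big\}.
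$$
As $2\pi^2/L_0<c$, Proposition~\ref{prop:long} gives $D\geq\delta(\cL)$, which is \eqref{eq:main}. The inequality is strict unless $L_1=0$.

\subsection{Rigidity}
A totally geodesic round hyperbolic disk clearly gives equality in \eqref{eq:main}. Conversely, suppose that $A\geq A_0$ and equality holds. By the last subsection $L_1=0$, that is, $\Gamma=\Gamma_0$ and $H\equiv0$. By \eqref{eq:simon} there is no closed minimal surface in $M$, so $\Sigma$ is connected. Fix $o\in\Gamma_0$. Since $A=L_0-\delta(L_0)$, equality holds in \eqref{eq:cone-bound} and \eqref{eq:split}. Hence, where $r_o>0$,
\begin{equation}\label{eq:equality}
\beta_o=0\ \text{ and }\ \Div_\Sigma\nabla r_o=\coth r_o\ \text{ on $\Sigma$},\qquad\langle\nabla r_o,\nu\rangle\geq0\ \text{ on $\Gamma$}.
\end{equation}

\subsubsection{Curvature}
By \eqref{eq:equality}, the restriction of $r_o$ to $\Sigma$ has unit gradient and Laplacian $\coth r_o$. The Riccati equation along its gradient lines shows that the Gauss curvature of $\Sigma$ is $-1$. Since $H\equiv0$ and $M$ has curvature at most $-1$, the Gauss equation then forces the second fundamental form to vanish.

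\subsubsection{Topology}
By \eqref{eq:equality}, the smooth field $-\nabla\cosh r_o$ is tangent to $\Sigma$, and nowhere points out of $\Sigma$ along $\Gamma$. So its forward flow maps $\Sigma$ into itself, and $r_o\to0$ uniformly along this flow. The set $\{r_o=0\}\subset\Sigma$ is finite, and $\Sigma$ is connected. Thus the flow deforms $\Sigma$ into a contractible neighborhood of a single point, and $\Sigma$ is a disk.

\subsubsection{Roundness}
By the equality case of Bol's inequality, $\Sigma$ is isometric to a round disk in $\Hyp^2$. Any two points of this disk are joined by a geodesic of $\Sigma$, which is also a geodesic of $M$ and so has distinct end points in $M$. Hence $\Sigma$ is embedded. This completes the proof of Theorem~\ref{thm:main}.

\begin{note}\label{note:stability}
The area hypothesis was not used for surfaces with a long boundary curve. So \eqref{eq:main} and its equality case hold for every $\Sigma$ which has a boundary component longer than $10^9$. The two estimates also describe the nearly extremal surfaces. Suppose that $A\geq A_0$ and $D\leq\delta(\cL)+\eps$ with $\eps<10^{-8}$. By Theorem~\ref{thm:short}, some $\Gamma_0$ has $L_0>10^9$. Then $c-2\pi^2/L_0>10^{-8}$, and Proposition~\ref{prop:long} gives $L_1\leq10^8\eps L_0$. Thus the remaining boundary length and the total mean curvature together amount to at most $10^8\eps$ times the length of a single boundary curve.
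\end{note}

\begin{note}\label{note:range}
By scaling, if $M$ has curvature at most $-\kappa<0$, then $\cL^2\geq4\pi A+\kappa A^2$ whenever $\kappa A\geq A_0$. This gives no information as $\kappa\to0$. Indeed, both halves of the proof rely on the exponential spreading of geodesics: it allows the weight in Proposition~\ref{prop:weighted}, bounds $\mu$ along a whole geodesic in Lemma~\ref{lem:tube}, and makes $\delta(\cL)-\delta(L_0)$ small when $L_0$ is large. If \eqref{eq:main} fails for some surface, then by Theorem~\ref{thm:main} its area is less than $A_0$. In that range our methods give only \eqref{eq:simon}, apart from the surfaces covered by Note~\ref{note:stability}.
\end{note}

\end{document}
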